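\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Soliton resolution near multi-solitons]{Soliton resolution near multi-solitons and multi-point mass quantization for $L^2$-critical nonlinear Schr\"odinger equations}
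\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the final behavior of all finite variance solutions that start near an outgoing multi-soliton of the focusing $L^2$-critical nonlinear Schr\"odinger equation in dimensions one and two. A global solution splits in $L^2$ into modulated ground states and a free wave. A solution that blows up splits into modulated ground states and a fixed $L^2$ function. The number of solitons, their widths and their distinct velocities are arbitrary. This follows from a quantization theorem for $H^1$ solutions of any mass: if each blow-up point carries a mass close to that of the ground state, then each carries exactly one ground state. Merle and Rapha\"el proved this when the total mass is close to that of the ground state, so that there is only one point. The main difficulty with several points is that the bubbles have unrelated scales and share one conserved energy. We construct a virial functional that can be summed over the bubbles, and we control its error by comparing each bubble with exact one-bubble solutions on logarithmically long intervals of rescaled time.
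\end{abstract}

\maketitle

\section{Introduction and formulation of main results}

\subsection{Introduction}

This paper concerns the focusing $L^2$-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=|u|^{p-1}u,\qquad p=1+\frac4d,\qquad d\in\{1,2\}.
\end{equation}
It is locally well-posed in $H^1(\R^d)$ and conserves the mass and the energy
\[
M(u)=\|u\|_{L^2}^2,\qquad E(u)=\frac12\|\na u\|_{L^2}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}.
\]
The {\it ground state} $Q$ is the positive radial decaying solution of $\Delta Q-Q+Q^p=0$, and $E(Q)=0$. Solutions with $M(u)<M(Q)$ are global and scatter \cite{D15}. At the mass $M(Q)$ one finds the {\it solitary waves}
\begin{equation}\label{Rk}
R_k(t,x)=(\la_k^0)^{-\frac d2}Q\Big(\frac{x-v_kt-x_k^0}{\la_k^0}\Big)e^{i(\frac12v_k\cdot x-\frac14|v_k|^2t+(\la_k^0)^{-2}t+\theta_k^0)}.
\end{equation}
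The {\it pseudo-conformal transform}
\begin{equation}\label{pc}
w(-1/t,x)=t^{\frac d2}e^{-\frac i4t|x|^2}u(t,tx),\qquad t>0,
\end{equation}
maps solutions to solutions. It turns a solitary wave into a solution that blows up at time $0$ at the point $v_k$.

Two conjectures guide the study of larger solutions. The {\it soliton resolution conjecture} predicts that a global solution eventually splits into solitons and a free wave. The {\it mass quantization conjecture} \cite{MR05b} predicts that a blow-up solution splits into finitely many point masses and an $L^2$ function. One further expects the point masses to be carried by solitons.

Many solutions that fit this picture have been constructed. Multi-solitons and multi-point blow-up solutions of \eqref{NLS} go back to Merle \cite{M90}, and their uniqueness is studied in \cite{CSZ23,CF21}. Solutions with nonzero radiation were obtained by Bourgain and Wang \cite{BW97} for one bubble and by R\"ockner, Su and Zhang \cite{RSZ24} for several. Fan \cite{F17} constructed log-log blow-up at several points, and Martel and Rapha\"el \cite{MaR18} constructed colliding bubbles. The starting point of the present work is the paper \cite{RSZ23} of R\"ockner, Su and Zhang. There multi-solitons are constructed in the presence of noise, and it is pointed out that their stability fails in the critical case.

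This instability raises the converse question: what happens to the solutions near a multi-soliton? A small perturbation can make one soliton collapse and another disperse. The orbital stability theory of Martel, Merle and Tsai \cite{MMT06} and the asymptotic stability theorems of Perelman \cite{P04} and Rodnianski, Schlag and Soffer \cite{RSS03} require stable solitons, so they do not apply to \eqref{NLS}.

For one soliton the answer comes from the work of Merle and Rapha\"el \cite{MR03,MR04,MR05a,MR05b,MR06,R05}. If the total mass is slightly above $M(Q)$, then every $H^1$ blow-up solution is the sum of one modulated ground state and a remainder that converges in $L^2$. At arbitrary mass, Kwak and Kwon \cite{KK26} excluded the self-similar rate and obtained the limiting profile of radial solutions. Very recently L.~Zhang \cite{Z26} proved that every $H^1$ blow-up solution concentrates at finitely many points, each carrying {\it at least} the mass $M(Q)$. These results leave open the values of the concentrated masses and the shape of the concentrating parts.

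We determine both when the concentrated masses are near the smallest possible value. There is no restriction on the number of points, the total mass or the blow-up rates. As a consequence we obtain soliton resolution in a full neighborhood of every outgoing multi-soliton.

\medskip
{\bf Notations.}
We write $\<f,g\>=\operatorname{Re}\int f\bar g\,dx$, $\Lambda=\frac d2+y\cdot\na$, $\Sigma=\{u\in H^1:\ xu\in L^2\}$ and
\[
S_I(u)=\int_I\!\int|u|^{p+1}dx\,dt,\qquad \|\ve\|_\cE^2=\int|\na\ve|^2+|\ve|^2e^{-|y|}\,dy .
\]
The symmetry group $\cG$ consists of the unitary maps
\[
(gf)(x)=\la^{-\frac d2}e^{i\gamma+i\xi\cdot(x-z)}f\Big(\frac{x-z}{\la}\Big),\qquad \la>0,\quad z,\xi\in\R^d,\quad\gamma\in\R .
\]
We call $\la$ the scale and $z$ the center of $g$, and we set $\dist(u)=\inf_{g\in\cG}\|u-gQ\|_{L^2}$. Given finitely many points, $\Omega_r$ is the set of $x$ at distance more than $r$ from all of them. The constants $c,C$ and those implicit in $\lesssim$ and $O(\cdot)$ depend only on $d$. Constants written $C_u$ may also depend on the solution and on the cutoffs and parameters fixed with it, but not on time.

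\subsection{Formulation of main results}

The first theorem describes the flow near a multi-soliton.

\begin{theorem}\label{Thm-multi}
Let $R_1,\dots,R_K$ be solitary waves \eqref{Rk} with distinct velocities, and let $r>0$. There exists $\delta_0>0$ with the following property. Let $T_0\ge1/\delta_0$, and let $u$ be the solution of \eqref{NLS} on its maximal interval $[T_0,T)$ with
\[
u(T_0)=\sum_{k=1}^KR_k(T_0)+h,\qquad \|h\|_{H^1}+T_0^{-1}\|xh\|_{L^2}\le\delta_0 .
\]
Then there are a set $\mathcal K\subset\{1,\dots,K\}$ and symmetries $g_k(t)\in\cG$, $k\in\mathcal K$, with scales $\la_k(t)$ and centers $z_k(t)$, such that $z_k(t)/t$ converges as $t\to T$ to a point within distance $r$ of $v_k$, and the following holds.

$(i)$ If $T=\infty$, then $\la_k(t)=o(\sqrt t)$ and, for some $u_+\in L^2$,
\[
\Big\|u(t)-\sum_{k\in\mathcal K}g_k(t)Q-e^{it\Delta}u_+\Big\|_{L^2}\to0\quad\text{as }t\to\infty .
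\]

$(ii)$ If $T<\infty$, then $\mathcal K\ne\emptyset$, $\la_k(t)=o(\sqrt{T-t})$ and, for some $u^*\in L^2$,
\[
\Big\|u(t)-\sum_{k\in\mathcal K}g_k(t)Q-u^*\Big\|_{L^2}\to0\quad\text{as }t\to T .
\]
\end{theorem}

\begin{remark}
The hypothesis concerns only the initial datum, and it holds on an open subset of $\Sigma$. The solution is not assumed to stay bounded in $H^1$ or close to the multi-soliton. The convergence holds along all times, not only along a sequence.
\end{remark}

To state the general result behind Theorem \ref{Thm-multi}, we recall the mass decomposition.

\begin{theorem}[L.~Zhang {\cite[Theorem 1.2]{Z26}}]\label{Thm-Z}
Let $u$ be an $H^1$ solution of \eqref{NLS} on $[0,T)$ that blows up at $T<\infty$. There are $u^*\in L^2$, distinct points $x_1,\dots,x_J$ with $J\ge1$, and masses $m_j\ge M(Q)$ such that
\[
|u(t)|^2dx\rightharpoonup|u^*|^2dx+\sum_{j=1}^Jm_j\delta_{x_j}\quad\text{as }t\to T .
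\]
For every $r>0$ one has $u(t)\to u^*$ in $L^2(\Omega_r)$ and $u\in L^{p+1}((0,T)\times\Omega_r)$. Moreover $\chi u\in L^2(0,T;H^{1/2})$ for every $\chi\in C_c^\infty(\R^d\setminus\{x_1,\dots,x_J\})$.
\end{theorem}

The central result of the paper is the following.

\begin{theorem}\label{Thm-quant}
There exists $\alpha^*>0$, depending only on $d\in\{1,2\}$, with the following property. Let $u$ be as in Theorem \ref{Thm-Z}, and assume that $m_j<M(Q)+\alpha^*$ for every $j$. Then
\[
m_j=M(Q),\qquad 1\le j\le J .
\]
Moreover, there are $g_j(t)\in\cG$, with centers tending to $x_j$ and scales $o(\sqrt{T-t})$, such that
\begin{equation}\label{resol}
\Big\|u(t)-\sum_{j=1}^Jg_j(t)Q-u^*\Big\|_{L^2}\to0\quad\text{as }t\to T .
\end{equation}
\end{theorem}

Let $u$ be a solution in $\Sigma$ that is global forward in time. By \eqref{pc} and Theorem \ref{Thm-Z}, its velocity distribution $t^d|u(t,tx)|^2dx$ has a limit as $t\to\infty$, and this limit has finitely many atoms.

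\begin{corollary}\label{Cor-global}
Suppose that these atoms, located at $v_1,\dots,v_J$ with $J\ge0$, all have mass less than $M(Q)+\alpha^*$. Then there are $u_+\in L^2$ and $g_j(t)\in\cG$, with centers $v_jt+o(t)$ and scales $o(\sqrt t)$, such that
\[
u(t)-\sum_{j=1}^Jg_j(t)Q-e^{it\Delta}u_+\to0\quad\text{in }L^2 .
\]
\end{corollary}

\begin{remark}
$(i)$ The constant $\alpha^*$ does not depend on $J$ or on $M(u)$. The hypothesis of Theorem \ref{Thm-quant} holds automatically if $M(u)<JM(Q)+\alpha^*$.

$(ii)$ Some bound on the $m_j$ is necessary, as the excited states and the solutions of \cite{MaR18} show. The scales in Corollary \ref{Cor-global} need not converge: the pseudo-conformal image of a log-log solution has scale of order $(t/\log\log t)^{1/2}$.

$(iii)$ We use the Spectral Property of Merle and Rapha\"el, Lemma \ref{Lem-spec}. It is proved in \cite{MR05a} for $d=1$, and with computer assistance in \cite{FMR06} for $d=2$. Apart from Theorem \ref{Thm-Z} and standard facts, the results that we quote are stated in the Appendix.

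$(iv)$ We do not treat solutions having one small and one large atom, nor the equation with noise considered in \cite{RSZ23}.
\end{remark}

Let us describe the proof of Theorem \ref{Thm-quant}. By Dodson's classification at the threshold, the piece $u_j$ of the solution near $x_j$ stays $L^2$-close to a modulated ground state. It therefore has a scale $\la_j$ and a contraction rate $b_j$. We must show that no excess mass accompanies the bubble into $x_j$. For this it suffices to prove that the kinetic energy of the radiation, integrated up to time $t$, is $o(|\log(T-t)|)$.

For one bubble such a bound comes from the local virial estimate of \cite{MR03,MR05a}. There the conserved energy controls the unstable direction of the remainder. Here only the total energy is conserved. As in \cite{MMT06}, we therefore add up local functionals. We control the unstable direction by a correction term built from the mass law. The energy of $u_j$ then enters the virial estimate linearly, with a universal coefficient, and the sum over $j$ sees only the total energy. The price is an error $b_j^8$ per unit of rescaled time.

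This error could be large if a bubble contracted and expanded many times. For one bubble this is prevented by a monotonicity found by Rapha\"el \cite{R05}, which again relies on the conserved energy. We recover it by comparing $u_j$ with exact one-bubble solutions over rescaled times of order $|\log\la_j|$. The comparison shows that a contraction can be stopped at scale $\la_j$ only by spending an amount of order $|\log\la_j|$ of the integrated kinetic energy. This is much more than the error that the contraction has produced, and so the estimate closes.

\medskip
Section \ref{Sec-loc} localizes the equation, and Section \ref{Sec-geo} gives the geometrical decomposition. Section \ref{Sec-lyap} constructs the Lyapunov type functional. Section \ref{Sec-dec} contains the comparison with one-bubble solutions. The main results are proved in Section \ref{Sec-main}, and Section \ref{Sec-app} is the Appendix.

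\section{Localized equations}\label{Sec-loc}

Let $u$ be as in Theorem \ref{Thm-Z}. Let $\chi\in C_c^\infty$, $0\le\chi\le1$, be equal to $1$ near $x_j$, with no other blow-up point in its support. Then
\begin{equation}\label{loc-eq}
(i\partial_t+\Delta)(\chi u)+F(\chi u)=f,\qquad f:=[\Delta,\chi]u+(\chi^p-\chi)F(u).
\end{equation}
The function $f$ has compact support away from the blow-up points. By Theorem \ref{Thm-Z}, its first term lies in $L^2_tH^{-1/2}$ and its second term lies in $L^{(p+1)/p}_{t,x}$. The Strichartz estimates, the dual local smoothing estimate and the Christ--Kiselev lemma give
\begin{equation}\label{duh}
\sup_{t''\in[t',T)}\Big\|\int_{t''}^te^{i(t-\tau)\Delta}f(\tau)\,d\tau\Big\|_{(L^\infty_tL^2_x\cap L^{p+1}_{t,x})([t',T))}\to0\quad\text{as }t'\to T .
\end{equation}
It follows that $S_{[t',T)}(\chi u)=\infty$ for every $t'<T$. Otherwise Duhamel's formula would make $\chi u(t)$ converge in $L^2$, which is impossible since $m_j>0$.

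\begin{lemma}\label{Lem-close}
For every $\delta>0$ there is $\alpha>0$ with the following property. If $m_j+M(\chi u^*)<M(Q)+\alpha$, then for all $t$ close to $T$ there is $g\in\cG$, with scale $\la$, such that
\[
\|\chi u(t)-gQ\|_{L^2}\le\delta,\qquad \la^2\le\delta\,(T-t).
\]
\end{lemma}

{\bf Proof.}
Suppose that the claim fails for some $\delta$. Then there are solutions $u_n$ with blow-up times $T_n$, and cutoffs $\chi_n$, that satisfy the hypothesis with $\alpha=1/n$ and violate the conclusion at times arbitrarily close to $T_n$.

Choose $t_n'$ so that the left side of \eqref{duh} is at most $1/n$. Then choose a time $t_n>t_n'$ at which the conclusion fails, such that $S_{[t_n',t_n]}(\chi_nu_n)\ge n$ and $M(\chi_nu_n(t_n))<M(Q)+1/n$. Let $V_n$ solve \eqref{NLS} with $V_n(t_n)=\chi_nu_n(t_n)$.

The norms $S_{[t_n',t_n]}(V_n)$ and $S_{[t_n,T_n)}(V_n)$, taken within the lifespan of $V_n$, tend to infinity. To see this, apply Lemma \ref{Lem-stab} on subintervals with endpoint $t_n$ on which $S(\chi_nu_n)$ equals a given large number. By Lemma \ref{Lem-thresh}, along a subsequence $g_n^{-1}V_n(t_n)\to Q$ in $L^2$ for some $g_n$ with scales $\la_n$.

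If $(T_n-t_n)/\la_n^2$ had a bounded subsequence, then comparison with $e^{it}Q$ by Lemma \ref{Lem-stab} would bound $S_{[t_n,T_n)}(V_n)$ along it. Hence the conclusion holds at $t_n$ for large $n$, a contradiction.
\hfill$\square$

\medskip
From now on $\delta>0$ is a small constant depending only on $d$. We choose $\alpha^*<M(Q)$ smaller than the corresponding $\alpha$ and than the constant $\alpha_0$ of Lemma \ref{Lem-MR}.

\section{Geometrical decomposition}\label{Sec-geo}

The operator $L_+=-\Delta+1-pQ^{p-1}$ is invertible on radial functions. Let $\rho$ be the radial solution of $L_+\rho=\frac14|y|^2Q$. We use a truncated version of the self-similar profile of \cite{MR03},
\[
Q_b=(Q+b^2\rho)\,e^{-\frac i4b|y|^2}.
\]
With $P=Q+b^2\rho$, a direct computation gives
\begin{equation}\label{Qb}
\Psi_b:=\Delta Q_b-Q_b+ib\Lambda Q_b+F(Q_b)=\Big(\Delta P-P+\frac{b^2}4|y|^2P+P^p\Big)e^{-\frac i4b|y|^2}.
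\end{equation}
Thus $\Psi_b$ is radial, $\Psi_b\overline{Q_b}$ is real, and each derivative of $\Psi_b$ is $O(b^4e^{-3|y|/4})$.

\begin{proposition}[Geometrical decomposition]\label{Prop-dec}
Every $u\in L^2$ with $\dist(u)\le2\delta$ has a unique decomposition
\[
u=g(Q_b+\ve),\qquad g\in\cG,\qquad |b|+\|\ve\|_{L^2}\lesssim\delta,
\]
such that
\begin{equation}\label{orth}
\<\ve,\Lambda Q_b\>=\<\ve,yQ_b\>=\<\ve,i\na Q_b\>=\<\ve,i\Lambda Q_b\>=\<\ve,i\Lambda^2Q_b\>=0 .
\end{equation}
For $u$ near $g_0Q$, the parameters $(g_0^{-1}g,b)$ are smooth functions of $g_0^{-1}u$ on a fixed ball around $Q$ for the norm $\|(1+|y|^2)^{-1/2}\,\cdot\,\|_{H^{-1}}$.
\end{proposition}

{\bf Proof.}
The conditions \eqref{orth} pair $u$ with Schwartz functions that depend smoothly on $(g,b)$. At $Q$ the tangent vectors of the family $gQ_b$ are $\Lambda Q$, $\na Q$, $iyQ$, $i|y|^2Q$ and $iQ$. The Jacobian matrix is triangular, by parity and because $\<Q,\Lambda Q\>=0$. Its diagonal entries are nonzero multiples of
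\[
\|\Lambda Q\|_{L^2}^2,\qquad \<\partial_lQ,y_lQ\>,\qquad \<|y|^2Q,\Lambda Q\>=-\|yQ\|_{L^2}^2,\qquad \<Q,\Lambda^2Q\>=-\|\Lambda Q\|_{L^2}^2 .
\]
The implicit function theorem applies. Uniqueness follows because $g^{-1}g'$ is close to the identity whenever $gQ$ is close to $g'Q$.
\hfill$\square$

\medskip
Let now $u\in C(I;H^1)$ satisfy
\begin{equation}\label{forced}
i\partial_tu+\Delta u+F(u)=f,\qquad f\in C(I;L^2),\qquad \dist(u(t))\le2\delta .
\end{equation}
The parameters are then $C^1$ functions of time. Introduce the rescaled time $ds=\la^{-2}dt$ and $U=Q_b+\ve$. Then
\begin{equation}\label{U-eq}
U_s=i\big(\Delta U-U+ib\Lambda U+F(U)\big)+\Big(\frac{\la_s}\la+b\Big)\Lambda U+X\cdot\na U-i\omega U-i\,\Xi\cdot yU-i\la^2g^{-1}f,
\end{equation}
where
\[
X=\frac{z_s}\la-2\la\xi,\qquad \Xi=\la\xi_s,\qquad \omega=\gamma_s-\xi\cdot z_s+\la^2|\xi|^2-1 .
\]
We set
\begin{gather*}
Mod=\Big|\frac{\la_s}\la+b\Big|+|\omega|+|b_s|+|X|+|\Xi|,\\
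\hat\ve=\min\{\delta,\|\ve\|_\cE\},\qquad \vf=\la^2\|e^{-|y|/4}g^{-1}f\|_{L^2}.
\end{gather*}

Only the $L^2$ norm of $\ve$ is small, and $\|\ve\|_\cE$ may be large. The weight $e^{-|y|}$ in $\|\ve\|_\cE$ can be replaced by any other exponential weight, up to equivalence of norms. The Gagliardo--Nirenberg inequality, on unit cubes and on $\R^d$, gives
\begin{equation}\label{GN}
\int e^{-|y|/2}|\ve|^kdy\lesssim\delta^{k-2}\|\ve\|_\cE^2\quad(2\le k\le p),\qquad \int|\ve|^{p+1}dy\lesssim\delta\|\ve\|_\cE^2 .
\end{equation}
The pairing of $\ve$ with an exponentially decaying function is $O(\hat\ve)$.

The linearized operator $\cM\ve=\Delta\ve-\ve+ib\Lambda\ve+F'(Q_b)\ve$ is symmetric for $\<\cdot,\cdot\>$. It satisfies
\begin{equation}\label{M-id}
\cM(iQ_b)=i\Psi_b,\qquad \cM(i|y|^2Q_b)=i|y|^2\Psi_b+4i\Lambda Q_b-2b|y|^2Q_b .
\end{equation}
By \eqref{GN}, for each smooth exponentially decaying test function $Z$ used below,
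\begin{equation}\label{test}
\big\<i(\Delta U-U+ib\Lambda U+F(U)),Z\big\>=\<i\Psi_b,Z\>-\<\ve,\cM(iZ)\>+O(\|\ve\|_\cE^2).
\end{equation}

\begin{proposition}[Control of modulation equations]\label{Prop-mod}
Under \eqref{forced},
\begin{equation}\label{mod}
Mod\lesssim\hat\ve+\|\ve\|_\cE^2+b^4+\vf,\qquad |X|+|\Xi|\lesssim\delta\|\ve\|_\cE+\|\ve\|_\cE^2+\vf .
\end{equation}
In particular $\hat\ve\,Mod\lesssim\|\ve\|_\cE^2+b^8+\vf$.
\end{proposition}

{\bf Proof.}
Differentiate \eqref{orth} and use \eqref{U-eq}. This gives a linear system for the quantities in $Mod$. Its matrix is within $O(\delta)$ of the invertible matrix of Proposition \ref{Prop-dec}, and \eqref{test} bounds its right side. This proves the first estimate.

For the second, use only the odd test functions $yQ_b$ and $i\na Q_b$. The radial function $\Psi_b$ does not contribute, and the parameters other than $X$ and $\Xi$ contribute $O(\hat\ve\,Mod)$. At $b=0$ one has $\cM(iyQ)=2i\na Q$ and $\cM\na Q=0$. So by \eqref{orth} the linear term in \eqref{test} is $O(|b|\|\ve\|_\cE)$.
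\hfill$\square$

\section{Local quantities and Lyapunov type functional}\label{Sec-lyap}

\subsection{Corrected virial functional}

For a solution of \eqref{forced} we set
\[
\nu=\|\ve\|_\cE^2+\la^2|\xi|^2 .
\]

\begin{proposition}[Control of local quantities]\label{Prop-vir}
There are functions $B$ and $L$ of $u$, smooth in the sense of Proposition \ref{Prop-dec}, with
\[
B=b\,(1+O(\delta)),\qquad L=-\log\la+O(\delta),
\]
such that under \eqref{forced}, with $\kappa=8/\|yQ\|_{L^2}^2$,
\begin{align}
B_s&\ge-\kappa\la^2E(u)+c\nu-C(b^8+\vf),\label{B}\\
|L_s-b|&\lesssim\delta|b|+\nu+\vf,\label{L}\\
|b_s|&\lesssim\sqrt\nu+\nu+b^4+\vf,\qquad |z_s|/\la\lesssim\sqrt\nu+\nu+\vf,\label{bz}\\
c\nu-C&\le\la^2E(u)\lesssim\sqrt\nu+\nu+b^4 .\label{En}
\end{align}
Complex conjugation of $u$ preserves $L$ and changes the signs of $b$ and $B$.
\end{proposition}

The point of \eqref{B} is that $\la^2E(u)$ appears with an exact constant coefficient and is not assumed to be small.

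\medskip
{\bf Proof.}
The estimates \eqref{bz} follow from \eqref{mod}. Put $a=\<\ve,Q_b\>$ and $E'(U)=-\Delta U-F(U)$.

$(i)$ {\it Energy.} By \eqref{Qb} we have $E'(Q_b)=-Q_b+ib\Lambda Q_b-\Psi_b$. Hence $2E(Q_b)=\<E'(Q_b),\Lambda Q_b\>=O(b^4)$, and \eqref{orth} gives
\begin{equation}\label{EU}
E(U)=-a+O(\|\ve\|_\cE^2+b^4).
\end{equation}
By \eqref{GN} we also have $E(U)\ge c\|\ve\|_\cE^2-C$. By \eqref{orth},
\[
\operatorname{Im}\int\bar U\na U=\operatorname{Im}\int\bar\ve\na\ve=O(\delta\|\ve\|_\cE).
\]
Therefore
\begin{equation}\label{Gal}
\la^2E(u)=E(U)+\tfrac12\la^2|\xi|^2M(u)+O(\delta\nu),
\end{equation}
and \eqref{En} follows.

$(ii)$ {\it Virial identity.} Let $\cN(U)=\frac1{p+1}\int|U|^{p+1}$. Since $\Delta\Lambda=(\Lambda+2)\Delta$,
\[
2E(U)-\<E'(U),\Lambda Q_b\>=\|\na\ve\|_{L^2}^2+\<\ve,\Lambda\Delta Q_b\>+\<F(U),\Lambda Q_b\>-2\cN(U).
\]
Expand the last two terms in powers of $\ve$. The constant term vanishes, and the linear term is $\<\ve,\Lambda F(Q_b)\>$. By homogeneity the quadratic term is $\frac12\cN'''(Q_b)(\ve,\ve,y\cdot\na Q_b)$. At $b=0$ this is the potential part of the form $H$ in Lemma \ref{Lem-spec}. The higher terms are $O(\delta\|\ve\|_\cE^2)$ by \eqref{GN}. By \eqref{Qb} and \eqref{orth}, the two linear terms add up to $\<\ve,\Lambda\Psi_b\>$. Thus
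\begin{equation}\label{vir0}
-\<E'(U),\Lambda Q_b\>=-2E(U)+H(\ve)+O(\delta\|\ve\|_\cE^2+b^4\hat\ve).
\end{equation}

Let $\theta(b)=\frac12\<Q_b,i\Lambda Q_b\>=\frac b4\|yQ_b\|_{L^2}^2$. By \eqref{orth},
\[
\<U,i\Lambda Q_b\>=2\theta(b),\qquad \<\Lambda U,i\Lambda Q_b\>=\<iU,i\Lambda Q_b\>=0 .
\]
We differentiate the first identity, using \eqref{U-eq} and $\<Q_b,i\Lambda\partial_bQ_b\>=\theta'(b)$. The terms with $X$ and $\Xi$ are $O((|X|+|\Xi|)\hat\ve)$ by parity. By \eqref{mod} and \eqref{vir0},
\begin{equation}\label{vir1}
\theta(b)_s=-2E(U)+H(\ve)+O\big(\delta\|\ve\|_\cE^2+b^4\hat\ve+|b_s|\hat\ve+\vf\big).
\end{equation}
Since $\theta'(0)=2/\kappa$, this and \eqref{EU} give
\begin{equation}\label{bs}
(1+O(\delta))\,b_s=\kappa a+O(\|\ve\|_\cE^2+b^4+\vf).
\end{equation}
By Lemma \ref{Lem-spec} and \eqref{orth} we have $H(\ve)\ge c\|\ve\|_\cE^2-Ca^2$. Inserting this and \eqref{bs} in \eqref{vir1}, we obtain
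\begin{equation}\label{vir2}
\theta(b)_s\ge-2E(U)+c\|\ve\|_\cE^2-C(a^2+b^8+\vf).
\end{equation}

$(iii)$ {\it The unstable direction.} Let $m(b)=\frac12(M(Q_b)-M(Q))$ and $\mu=a+m(b)$. Then $\mu_s=\<U_s,Q_b\>+b_s\<\ve,\partial_bQ_b\>$. By \eqref{M-id}, \eqref{test} and \eqref{mod},
\[
|\mu_s|\lesssim b^4\hat\ve+\|\ve\|_\cE^2+\hat\ve\,Mod+\vf\lesssim\|\ve\|_\cE^2+b^8+\vf .
\]
Put $\zeta=\mu b-\int_0^bm(b')\,db'$. Then $\zeta=O(\delta|b|)$, and by \eqref{bs}
\[
\zeta_s=ab_s+b\mu_s\ge ca^2-C(\delta\|\ve\|_\cE^2+b^8+\vf).
\]
We define $B=\frac\kappa2(\theta(b)+C_1\zeta)$, where $C_1$ is large enough to cancel the term $a^2$ in \eqref{vir2}. Together with \eqref{Gal}, this proves \eqref{B} for small $\delta$.

$(iv)$ {\it The scale.} Test \eqref{U-eq} with $|y|^2Q_b$. We have $\<\Lambda Q_b,|y|^2Q_b\>=-\|yQ_b\|_{L^2}^2$ and $\<\partial_bQ_b,|y|^2Q_b\>=O(|b|)$. By \eqref{orth} and \eqref{M-id}--\eqref{mod},
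\[
\<\ve,|y|^2Q_b\>_s=-\Big(\frac{\la_s}\la+b\Big)\|yQ_b\|_{L^2}^2+O(\delta|b|+\|\ve\|_\cE^2+\vf).
\]
Hence $L=-\log\la-\<\ve,|y|^2Q_b\>/\|yQ_b\|_{L^2}^2$ satisfies \eqref{L}. The last assertion of the proposition follows from $\overline{Q_b}=Q_{-b}$.
\hfill$\square$

\subsection{Exact one-bubble solutions}

Part $(i)$ of the next proposition is a form of Rapha\"el's monotonicity \cite{R05}. Part $(iii)$ is a uniform version of the convergence theorem of Merle and Rapha\"el.

\begin{proposition}[Persistence of contraction]\label{Prop-exact}
There is $C_0>0$ with the following property. Let $V$ be an $H^1$ solution of \eqref{NLS} with $M(V)\le M(Q)+\alpha^*$ and $\dist(V)\le2\delta$ on an interval $[s_0,s_1]$ of rescaled time. Set
\[
Y=B-C_0\sqrt{E(V)_+}\,e^{-L},
\]
and assume that $Y(s_0)>0$. Then $Y>0$ on $[s_0,s_1]$, and for $s_0\le s'\le s''\le s_1$:

$(i)$ $Y(s')^{-7}\le Y(s_0)^{-7}+C(s'-s_0)$;

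$(ii)$ $\big|L(s'')-L(s')-\int_{s'}^{s''}b\,ds\big|\le1+\frac12\int_{s'}^{s''}b\,ds$;

$(iii)$ $\int_{s'}^{s''}b^8ds\le\eta\int_{s'}^{s''}b\,ds+C_\eta$ for every $\eta>0$, where $C_\eta$ does not depend on $V$.
\end{proposition}

{\bf Proof.}
Here $\vf=0$. Let $\beta=B-Y$. Where $Y\ge0$ we have $0\le\beta\lesssim b\lesssim\delta$ and $\la^2E(V)_+\lesssim C_0^{-2}\beta b$. For large $C_0$, \eqref{B} and \eqref{L} give
\begin{equation}\label{Y}
Y_s=B_s+\beta L_s\ge\tfrac14\beta b-Cb^8\ge\tfrac18\beta b-CY^8 .
\end{equation}
This proves the positivity of $Y$ and $(i)$. Integrating \eqref{B} gives $\int\nu\,ds\lesssim\delta+\int b^2ds$, and then \eqref{L} gives $(ii)$.

Suppose that $(iii)$ fails for some $\eta$. Then there are solutions $V_n$ and intervals on which $Y>0$ and $\int(b^8-\eta b)\,ds\ge n$. Move the left endpoint to a point where the primitive of $b^8-\eta b$ is minimal, and call this point $s=0$. We obtain
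\begin{equation}\label{prim}
\int_0^s(b^8-\eta b)\,ds'\ge0\qquad\text{for }0\le s\le s_n,\qquad s_n\to\infty .
\end{equation}
In particular $b(0)^7\ge\eta$. By scaling and translation we may assume that $t=0$, $\la=1$ and $z=0$ at $s=0$.

By $(ii)$, $\la$ is bounded above and below on bounded intervals of $s$. By \eqref{En}, $\nu$ is bounded. So the $V_n$ are bounded in $H^1$ on the corresponding time intervals. A subsequence converges to a solution $V$ of \eqref{NLS}, weakly in $H^1$ at each time and locally uniformly in time in $L^2_{\rm loc}$. The parameters converge by Proposition \ref{Prop-dec}. Thus $V$ satisfies $\dist(V)\le2\delta$ and \eqref{prim} for all $s\ge0$.

The difference $V_n(0)-V(0)$ has small mass, hence nonnegative energy. By the Brezis--Lieb lemma, $E(V)\le\liminf E(V_n)$. So $Y(0)\ge0$ and $B(0)>0$ for $V$, and \eqref{Y} shows that $Y>0$ for $s>0$. By $(i)$ and $(ii)$ we have $b\gtrsim s^{-1/7}$ and $L\gtrsim s^{6/7}$ for large $s$. Therefore $\int_0^\infty b\,ds=\infty$, and $V$ blows up at the finite time $\int_0^\infty\la^2ds$.

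By Lemma \ref{Lem-MR}, $V$ converges weakly to $Q$ modulo $\cG$. Hence $b\to0$ by Proposition \ref{Prop-dec}. This contradicts \eqref{prim}.
\hfill$\square$

\subsection{Lyapunov type functional}

In the rest of this section, and in Sections \ref{Sec-dec} and \ref{Sub-unif}, $u$ satisfies the hypotheses of Theorem \ref{Thm-quant}. Fix $r>0$ so that the balls $B(x_j,4r)$ are disjoint and
\[
m_j+\|u^*\|_{L^2(B(x_j,2r))}^2<M(Q)+\alpha^* .
\]
Choose smooth $\chi_0,\dots,\chi_J\ge0$ with $\sum_{j=0}^J\chi_j^2=1$, such that for $j\ge1$ the function $\chi_j$ equals $1$ on $B(x_j,r)$ and is supported in $B(x_j,2r)$. Put $u_j=\chi_ju$.

By Lemma \ref{Lem-close}, each $u_j$ with $j\ge1$ satisfies \eqref{forced} on some interval $[t_0,T)$. We add the index $j$ to its parameters, including the rescaled time $s_j$. Then
\begin{equation}\label{lam}
\la_j^2\le T-t,\qquad z_j(t)\to x_j,
\end{equation}
where the second statement follows from the strong convergence of $u$ away from the blow-up points. Define
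\[
\cD=1+\|\na u_0\|_{L^2}^2+\sum_{j=1}^J\frac{\nu_j}{\la_j^2},\qquad N(t)=\int_{t_0}^t\cD\,dt',\qquad \Gamma(t)=\sum_{j=1}^J\int_{t_0}^tb_j^8\,ds_j .
\]
The quantity $\cD$ controls the kinetic energy of the radiation. Indeed, for $R>0$,
\begin{equation}\label{grad}
\|\na u_j\|_{L^2(|x-z_j|\ge R)}^2\lesssim\la_j^{-2}\big(\nu_j+e^{-R/\la_j}\big).
\end{equation}
Since $|\na u|^2\le\sum_{j\ge0}|\na u_j|^2$, we get $\|\na u\|_{L^2(\Omega_{r/2})}^2\lesssim\cD$ for $t_0$ close to $T$. So the forcing in \eqref{loc-eq} has $L^2$ norm at most $C_u\cD$. It is supported at distance at least $r/2$ from $z_j$, and therefore
\begin{equation}\label{phi}
\vf_j=o(1)\,\la_j^2\cD\qquad\text{as }t\to T .
\end{equation}

\begin{proposition}[Control of radiation]\label{Prop-sum}
For $t_0$ close to $T$ and all $t\in[t_0,T)$,
\[
N(t)\le C_u+C\,\Gamma(t).
\]
\end{proposition}

{\bf Proof.}
We have $\|\na u\|_{L^2}^2=\sum_{j\ge0}\|\na u_j\|_{L^2}^2-\sum_{j\ge0}\|u\na\chi_j\|_{L^2}^2$. By the conservation of mass and energy,
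\[
\sum_{j=1}^JE(u_j)\le C_u-\frac12\|\na u_0\|_{L^2}^2+\int_{\Omega_r}|u|^{p+1}dx .
\]
The family $u(t)$ is precompact in $L^2(\Omega_{r/2})$. So by the Gagliardo--Nirenberg inequality, the last integral is at most $\eta\cD+C_u$ for any given $\eta>0$. Now divide \eqref{B} by $\la_j^2$, sum over $j$ and use \eqref{phi}. This gives
\[
\frac d{dt}\sum_{j=1}^JB_j\ge c\,\cD-C_u-C\sum_{j=1}^J\frac{b_j^8}{\la_j^2}.
\]
Since the $B_j$ are bounded, integration completes the proof.
\hfill$\square$

\section{Decoupling of the bubbles}\label{Sec-dec}

Fix $\eta\in(0,1)$. We take $t_0$ close to $T$, depending on $u$ and $\eta$. By \eqref{lam}, every $L_j$ is then as large as we wish on $[t_0,T)$. In this section $j\ge1$ is fixed, and we drop it from the parameters of $u_j$.

By \eqref{L} and \eqref{phi} we have $|dL|\lesssim ds+dN$. In particular $s+N\to\infty$ as $t\to T$. Let $c_1>0$ be a small constant depending only on $d$. Define times $t_k\uparrow T$ by
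\[
(s+N)(t_{k+1})-(s+N)(t_k)=c_1\ell_k,\qquad \ell_k:=L(t_k).
\]
Put $I_k=[t_k,t_{k+1}]$. For $k\ge1$ put $\hat I_k=[t_{k-1},t_{k+2}]$. Since $c_1$ is small,
\begin{equation}\label{Lk}
0.9\,\ell_k\le L\le1.1\,\ell_k\qquad\text{on }\hat I_k .
\end{equation}
We call $I_k$ {\it costly} if $N$ increases more than $s$ on it. In that case $N$ increases by at least $c_1\ell_k/2$.

For $k\ge1$, let $E_k$ be the minimum of $E(u_j)$ on $\hat I_k$. Let $V_k$ be the solution of \eqref{NLS} that coincides with $u_j$ at a time where this minimum is attained.

\begin{proposition}[Comparison]\label{Prop-comp}
The solution $V_k$ exists on $\hat I_k$ and satisfies $\dist(V_k)\le2\delta$ there. At each time of $\hat I_k$, its parameters $b$, $B$, $L$ and $\log\la$ differ from those of $u_j$ by $O(e^{-\ell_k/2})$.
\end{proposition}

{\bf Proof.}
Let $\vartheta\in C_c^\infty(B(x_j,r))$ be equal to $1$ on $B(x_j,r/2)$, and put $W=\vartheta(u_j-V_k)$. On the support of $\vartheta$ the function $u_j=u$ solves \eqref{NLS}. Hence
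\begin{equation}\label{W}
|(i\partial_t+\Delta)W|\lesssim(|u_j|^{p-1}+|V_k|^{p-1})|W|+\big|[\Delta,\vartheta](u_j-V_k)\big| .
\end{equation}
We argue by continuity from the time at which $W=0$, under the assumption $\|W\|_{L^2}\le e^{-\ell_k/4}$.

The mass of $u_j(t)$ converges as $t\to T$, so $M(V_k)-M(u_j(t))$ is as small as we wish. For the symmetry $g$ of Lemma \ref{Lem-close}, the same holds for $\<V_k-u_j,gQ\>$. Expanding $\|V_k-gQ\|_{L^2}^2$, we get $\dist(V_k)<2\delta$. In the rescaled variable, $1-\vartheta$ is supported in $|y|\ge r/(4\la)$. So by Proposition \ref{Prop-dec}, the parameters of $V_k$ and $u_j$ differ by $O(\|W\|_{L^2}+\la/r)$.

By \eqref{En} and the inequality $E(V_k)\le E(u_j(t))$,
\[
\|\na V_k\|_{L^2}^2\lesssim\la^{-2}+\|\na u_j\|_{L^2}^2\lesssim\la^{-2}+\cD=\frac d{dt}(s+N).
\]
In particular $V_k$ cannot blow up. By the Gagliardo--Nirenberg inequality, on the interval under consideration
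\[
S(u_j)+S(V_k)\lesssim\int\big(\|u_j\|_{H^1}^2+\|V_k\|_{H^1}^2\big)dt\lesssim c_1\ell_k .
\]
By \eqref{Lk} we have $|\hat I_k|\lesssim\ell_ke^{-1.8\ell_k}$. So by the Cauchy--Schwarz inequality, the commutator in \eqref{W} has norm at most $C_u\ell_ke^{-0.9\ell_k}$ in $L^1_tL^2_x$. Here $C_u$ depends only on $\vartheta$.

Split the interval into $O(c_1\ell_k)$ pieces on which $S(u_j)+S(V_k)$ is small, and apply the Strichartz estimate on each piece. We obtain
\[
\|W\|_{L^\infty_tL^2_x}\le C_u\,e^{Cc_1\ell_k}\,\ell_k\,e^{-0.9\ell_k}\le e^{-\ell_k/2}.
\]
This closes the continuity argument.
\hfill$\square$

\medskip
We say that a time $t\in I_k$, $k\ge1$, is {\it falling} if
\[
B(t)-C_0\sqrt{(E_k)_+}\,e^{-L(t)}\ge L(t)^{-2/3}.
\]
We say that it is {\it rising} if the same holds with $-B$ in place of $B$.

\begin{lemma}\label{Lem-step}
Let $t\in I_k$ be falling. Then $b\gtrsim\ell_k^{-2/3}$ on $[t,t_{k+2}]$, and for $t\le t'\le t''\le t_{k+2}$,
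\begin{equation}\label{step}
L(t'')-L(t')\ge\frac13\int_{t'}^{t''}b\,ds-2,\qquad \int_{t'}^{t''}b^8ds\le\eta\int_{t'}^{t''}b\,ds+C_\eta+1 .
\end{equation}
If $I_{k+1}$ is not costly, then $L(t_{k+2})\ge L(t)+c\,\ell_k^{1/3}$, and the time $t_{k+2}\in I_{k+2}$ is falling.
\end{lemma}

{\bf Proof.}
By Proposition \ref{Prop-comp}, the function $Y$ of $V_k$ satisfies $Y(t)\ge L(t)^{-2/3}-Ce^{-\ell_k/2}$. So Proposition \ref{Prop-exact} applies to $V_k$ on $[t,t_{k+2}]$. The rescaled length of this interval is $O(\ell_k)$. Part $(i)$ of that proposition, transferred back to $u_j$, gives
\begin{equation}\label{Blow}
B\ge L(t)^{-2/3}(1-\ell_k^{-3})\qquad\text{on }[t,t_{k+2}].
\end{equation}
Parts $(ii)$ and $(iii)$ give \eqref{step}.

Suppose that $I_{k+1}$ is not costly. Then its rescaled length is at least $c\,\ell_k$, and the mean of $dN/ds=\la^2\cD$ over it is at most $1$. So there is a time $t'$ in its first half, measured in $s$, at which $\nu\le2$. By \eqref{En}, $E(u_j(t'))\lesssim e^{2L(t')}$.

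By \eqref{step} and \eqref{Blow}, $L(t_{k+2})$ exceeds both $L(t)$ and $L(t')$ by at least $c\,\ell_k^{1/3}$. Since $t'\in\hat I_{k+2}$, it follows that
\[
\sqrt{(E_{k+2})_+}\,e^{-L(t_{k+2})}\lesssim e^{-c\ell_k^{1/3}},\qquad L(t_{k+2})^{-2/3}\le L(t)^{-2/3}\big(1-c\,\ell_k^{-2/3}\big).
\]
Together with \eqref{Blow}, this shows that $t_{k+2}$ is falling.
\hfill$\square$

\medskip
The {\it run} starting at a falling time $t\in I_k$ is the union of the steps
\[
[t,t_{k+2}],\quad[t_{k+2},t_{k+4}],\quad\dots,
\]
continued up to and including the first step that ends with a costly interval. If there is no such step, the run is $[t,T)$.

\begin{corollary}\label{Cor-run}
Let $t'$ belong to the run starting at $t$.

$(i)$ We have $\int_t^{t'}b^8ds\lesssim\eta L(t')$.

$(ii)$ On the part of the run after $t'$ we have $L\ge L(t')-C$. This part has length at most $e^{-3L(t')/2}$.

$(iii)$ If the run ends at $t''<T$, then $N(t'')-N(t)\gtrsim L(t'')$.
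\end{corollary}

{\bf Proof.}
Lemma \ref{Lem-step} applies to every step. Within a step $L$ decreases by at most $2$. Each step except the last increases it by at least $cL^{1/3}$. So there are $O(L(t')^{2/3})$ steps up to time $t'$. Summing \eqref{step} over them gives
\[
\int_t^{t'}b^8ds\le3\eta L(t')+C(1+C_\eta)L(t')^{2/3}.
\]
This proves $(i)$, since $L$ is large. Each step has rescaled length $O(L)$, and $dt\lesssim e^{-2L}ds$. This proves $(ii)$. Part $(iii)$ holds because the run ends with a costly interval.
\hfill$\square$

\medskip
By time reversal, a rising time starts a {\it backward run} with the corresponding properties. It is continued into the past until it has crossed a costly interval at the end of a step, or until it reaches $[t_0,t_2]$.

\section{Proof of main results}\label{Sec-main}

\subsection{Uniform estimates}\label{Sub-unif}

\begin{theorem}[Uniform estimates]\label{Thm-unif}
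Under the hypotheses of Theorem \ref{Thm-quant},
\[
N(t)+\Gamma(t)=o(|\log(T-t)|)\qquad\text{as }t\to T .
\]
\end{theorem}

{\bf Proof.}
Changing $t_0$ changes $N+\Gamma$ by a constant. So we may fix a small $\eta>0$ and take $t_0$ as in Section \ref{Sec-dec}. We first estimate $\int_{t_0}^tb^8ds$ for one bubble, whose index we omit. The interval $[t_0,t_2]$ contributes $C_u$.

{\it Step 1. Falling and rising times.}
Start a run at the first falling time. When it ends, start a new run at the next falling time, and so on. These selected runs cover all falling times and have disjoint interiors.

By Corollary \ref{Cor-run} $(i)$ and $(iii)$, the runs that have ended by time $t$ contribute at most $C\eta N(t)$. A run that is in progress at time $t$ contributes at most $C\eta L(t)$.

In the same way we cover the rising times in $[t_0,t]$ by backward runs, proceeding from $t$ into the past. They contribute at most $C\eta N(t)+C_u$.

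{\it Step 2. The remaining times.}
Let a time in $I_k$ be neither falling nor rising. Since $E_k\le E(u_j)$, estimate \eqref{En} gives
\[
b^2\lesssim L^{-4/3}+\sqrt\nu+\nu+b^4 .
\]
As $|b|\lesssim\delta$, we have either $|b|\lesssim L^{-2/3}$ or $b^4\lesssim\nu$. Since $L$ is large, in both cases
\begin{equation}\label{rest}
b^8\le\eta\,\frac{b^4}{L^2}+C\delta\nu .
\end{equation}
To integrate the first term, we note that by \eqref{L} and \eqref{bz}, at all times,
\[
\Big(-\frac{b^3}L\Big)_s=\frac{b^3L_s}{L^2}-\frac{3b^2b_s}L\ge\frac{b^4}{4L^2}-C(\nu+b^8+\vf).
\]
Hence $\int_{t_0}^tb^4L^{-2}ds\lesssim1+N(t)+\Gamma(t)$.

{\it Step 3. Summation over the bubbles.}
Let $\cL(t)$ be the largest $L_j(t)$ among the bubbles that have a selected run in progress at time $t$. Put $\cL(t)=0$ if there is no such bubble. Since $\sum_j\int_{t_0}^t\nu_j\,ds_j\le N(t)$, Steps 1 and 2 give
\[
\Gamma\le C_u+C\delta N+C\eta J(N+\Gamma)+C\eta J\cL .
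\]
We combine this with Proposition \ref{Prop-sum}. For $\delta$ small depending only on $d$, and $\eta J$ small, we obtain
\begin{equation}\label{NL}
N(t)+\Gamma(t)\le C_u+C\eta J\,\cL(t).
\end{equation}

{\it Step 4. The bound $\cL(t)\le|\log(T-t)|$ for $t$ close to $T$.}
Suppose that this bound fails at a time $\tau_0$ close to $T$. Consider a bubble $j$ that realizes $\cL(\tau_0)$. By Corollary \ref{Cor-run} $(ii)$, its run ends at a time $\tau_1\le\tau_0+e^{-3\cL(\tau_0)/2}<T$. By $(ii)$ and $(iii)$,
\[
N(\tau_1)\ge c\,L_j(\tau_1)\ge c\,(\cL(\tau_0)-C).
\]
If $\eta J$ is small and $\tau_0$ is close to $T$, then \eqref{NL} forces $\cL(\tau_1)\ge2\cL(\tau_0)$.

We repeat the argument at $\tau_1$, and so on. This produces times $\tau_n$ with
\[
\cL(\tau_n)\ge2^n\cL(\tau_0),\qquad 0\le\tau_n-\tau_0\le2(T-\tau_0)^{3/2}.
\]
These times stay in a compact subinterval of $[t_0,T)$, on which every $L_j$ is bounded. This is a contradiction.

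By \eqref{NL} and Step 4, $\limsup_{t\to T}(N+\Gamma)/|\log(T-t)|\le C\eta J$. Letting $\eta\to0$ completes the proof.
\hfill$\square$

\subsection{Proof of main results}

{\bf Proof of Theorem \ref{Thm-quant}.}
Let $n_k$ be the increment of $N+\Gamma$ on $[T-2^{-k},T-2^{-k-1}]$. By Theorem \ref{Thm-unif}, the Ces\`aro means of $n_k$ tend to zero. The same is then true of $\sum_{i\ge0}2^{-i/2}(n_{k+i}+\sqrt{n_{k+i}})$. So this sum tends to zero along a subsequence of $k$.

We work along this subsequence and put $\tau=2^{-k}$. By \eqref{lam} and the Cauchy--Schwarz inequality,
\begin{equation}\label{small1}
\int_{T-\tau}^T\big(\sqrt\cD+\la_j\cD\big)dt=o(\sqrt\tau).
\end{equation}
Moreover, there is a time $t_*\in[T-\tau,T-\tau/2]$ with
\begin{equation}\label{small2}
\tau\,\cD(t_*)=o(1),\qquad \nu_j(t_*)+b_j(t_*)^8=o(1).
\end{equation}
By \eqref{bz}, \eqref{phi} and \eqref{small1}, we have $|z_j-x_j|=o(\sqrt\tau)$ on $[T-\tau,T)$.

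Fix $A\ge1$ and put $R=A\sqrt\tau$. Let $\psi$ be a smooth cutoff equal to $1$ on $B(x_j,R)$, supported in $B(x_j,2R)$, with $0\le\psi\le1$ and $|\na\psi|\lesssim1/R$. For $d\in\{1,2\}$ and every $\varrho>0$,
\[
\int_{|y|\le\varrho}|\ve|^2dy\lesssim\varrho\,\|\ve\|_{L^2}\|\na\ve\|_{L^2}.
\]
Together with \eqref{small2}, this gives
\[
\int\psi|u(t_*)|^2dx\le M(Q)+C\big(b_j^2+\sqrt{\nu_j}+R\sqrt\cD\big)(t_*)=M(Q)+o(1).
\]
On the other hand, the local conservation of mass and \eqref{grad} give
\[
\Big|\frac d{dt}\int\psi|u|^2dx\Big|\lesssim\frac1R\|\na u_j\|_{L^2(|x-z_j|\ge R/2)}\lesssim\frac1R\Big(\sqrt\cD+\frac{\sqrt\tau}{R^2}\Big).
\]
Integrating from $t_*$ to $T$ and using \eqref{small1}, we find $m_j\le M(Q)+o(1)+CA^{-3}$. We let first $k\to\infty$ and then $A\to\infty$. Since $m_j\ge M(Q)$, we conclude that $m_j=M(Q)$.

Now let $\delta'>0$ be arbitrary. Since $m_j=M(Q)$, Lemma \ref{Lem-close} applies with $\delta'$ in place of $\delta$ to cutoffs $\tilde\chi_j$ with sufficiently small supports. We may also arrange that $\|\tilde\chi_ju^*\|_{L^2}\le\delta'$. By Theorem \ref{Thm-Z}, $(1-\sum_j\tilde\chi_j)(u(t)-u^*)\to0$ in $L^2$.

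Hence, for $t$ close to $T$, there are $g_j$ with squared scales at most $\delta'(T-t)$ for which the norm in \eqref{resol} is at most $3J\delta'$. Their centers lie arbitrarily close to the supports of the $\tilde\chi_j$. Letting $\delta'\to0$ slowly as $t\to T$ completes the proof.
\hfill$\square$

\medskip
{\bf Proof of Corollary \ref{Cor-global}.}
The transform $w$ in \eqref{pc} is an $H^1$ solution on some interval $[-1/T_0,0)$. The measure $|w(-1/t)|^2dx$ is the velocity distribution of $u$.

If $w$ does not blow up at time $0$, then $J=0$ and $w$ has a limit $w^*$ in $L^2$. Otherwise Theorem \ref{Thm-quant} applies to $w$. In both cases
\[
w(t')-e^{it'\Delta}w^*-\sum_{j=1}^J\tilde g_j(t')Q\to0\quad\text{in }L^2\text{ as }t'\uparrow0 .
\]
Here $\tilde g_j$ has center $\tilde z_j\to v_j$ and scale $\tilde\la_j=o(|t'|^{1/2})$.

The transform \eqref{pc} is unitary and maps free waves to free waves. At time $t=-1/t'$, it maps $\tilde g_jQ$ to $g_j\big(e^{\frac i4t\tilde\la_j^2|y|^2}Q\big)$, where $g_j$ has scale $t\tilde\la_j$ and center $t\tilde z_j$. Since $t\tilde\la_j^2\to0$, the quadratic phase can be dropped.
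\hfill$\square$

\medskip
{\bf Proof of Theorem \ref{Thm-multi}.}
We may assume that $|v_k-v_l|>8r$ for $k\ne l$. We form $\Omega_r$ with respect to the points $v_k$. Let $w$ be given by \eqref{pc} on $[-\tau_0,-1/T)$, where $\tau_0=1/T_0$. In this proof $o(1)$ refers to $\delta_0\to0$, and the constants may depend on $r$ and the $R_k$.

Near $x=v_kT_0$, the factor $e^{-i|x|^2/(4T_0)}$ cancels the Galilean phase of $R_k(T_0)$. So $\tilde u=e^{-i|x|^2/(4T_0)}u(T_0)$ is within $o(1)$ in $H^1$ of a sum of ground states at rest, centered at the points $v_kT_0+x_k^0$. In particular
\[
\tau_0^2E(w)=E(\tilde u)=o(1).
\]
For a weight $\psi\in C^2_b$ put $\mathcal V_\psi=\int\psi|w|^2dx$, so that $\mathcal V_\psi'=2\operatorname{Im}\int\bar w\,\na\psi\cdot\na w\,dx$. If $\na\psi(v_k)=0$ for all $k$, then
\begin{equation}\label{init}
\mathcal V_\psi(-\tau_0)=M(Q)\sum_k\psi(v_k)+o(1),\qquad \tau_0\mathcal V_\psi'(-\tau_0)=o(1).
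\end{equation}

Take the weight $\Phi$ of Lemma \ref{Lem-Zvir}. As long as $\|w\|_{L^2(\Omega_r)}^2\le m_*$, we can integrate the inequality of that lemma and use \eqref{init}. We obtain
\begin{equation}\label{conc}
\mathcal V_\Phi(t)+4\int_{-\tau_0}^t(t-t')\|\na w(t')\|_{L^2(\Omega_{2r})}^2dt'=o(1).
\end{equation}
Since $\Phi\ge r^2$ on $\Omega_r$, a continuity argument shows that \eqref{conc} and $\|w\|_{L^2(\Omega_r)}=o(1)$ hold on the whole interval $[-\tau_0,-1/T)$.

Let $\psi_k$ be a smooth cutoff equal to $1$ on $B(v_k,5r/2)$ and supported in $B(v_k,3r)$. The virial identity and the Gagliardo--Nirenberg inequality give
\[
|\mathcal V_{\psi_k}''|\le C\big(1+\|\na w\|_{L^2(\Omega_{2r})}^2\big).
\]
By \eqref{init} and \eqref{conc}, $\mathcal V_{\psi_k}(t)=M(Q)+o(1)$ uniformly in $t$.

Every atom of the limit of $|w|^2dx$ at time $-1/T$ has mass at least $M(Q)$. So for small $\delta_0$, all atoms lie in the closed balls $\bar B(v_k,r)$. Each ball contains at most one atom, and its mass is less than $M(Q)+\alpha^*$. Let $\mathcal K$ be the set of $k$ whose ball contains an atom.

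If $T=\infty$, Corollary \ref{Cor-global} gives $(i)$. If $T<\infty$, the blow-up points of $u$ are those of $w$ multiplied by $T$, and they carry the same masses. Theorem \ref{Thm-quant} then gives $(ii)$.
\hfill$\square$

\section{Appendix}\label{Sec-app}

We collect the known results used above. Throughout, $d\in\{1,2\}$. For $\ve=\ve_1+i\ve_2$ let
\[
H(\ve)=\int|\na\ve|^2dy+\frac2d\int Q^{\frac4d-1}\,(y\cdot\na Q)\,\Big(\big(1+\tfrac4d\big)\ve_1^2+\ve_2^2\Big)dy .
\]

\begin{lemma}[Spectral Property \cite{FMR06,MR05a}]\label{Lem-spec}
For all $\ve\in H^1$,
\begin{align*}
H(\ve)\ge c\|\ve\|_\cE^2-C\big(&\<\ve_1,Q\>^2+\<\ve_1,\Lambda Q\>^2+|\<\ve_1,yQ\>|^2\\
&+\<\ve_2,\Lambda Q\>^2+\<\ve_2,\Lambda^2Q\>^2+|\<\ve_2,\na Q\>|^2\big).
\end{align*}
\end{lemma}

\begin{lemma}[Stability \cite{TVZ08}]\label{Lem-stab}
For all $A,\eta>0$ there is $\eta'>0$ with the following property. Let $\tilde V\in C(I;L^2)$ solve $(i\partial_t+\Delta)\tilde V+F(\tilde V)=f$ with $S_I(\tilde V)\le A$. Let $t'\in I$ and $V_0\in L^2$ satisfy
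\[
\|V_0-\tilde V(t')\|_{L^2}+\Big\|\int_{t'}^te^{i(t-\tau)\Delta}f(\tau)\,d\tau\Big\|_{L^{p+1}(I\times\R^d)}\le\eta' .
\]
Then the solution $V$ of \eqref{NLS} with $V(t')=V_0$ exists on $I$, and $S_I(V-\tilde V)\le\eta$.
\end{lemma}

\begin{lemma}[Rigidity at the threshold]\label{Lem-thresh}
Let $V_n$ be solutions of \eqref{NLS} with $\limsup M(V_n)\le M(Q)$. Assume that $S(V_n)$ tends to infinity both before and after the times $t_n$. Then, along a subsequence, $g_n^{-1}V_n(t_n)\to Q$ in $L^2$ for some $g_n\in\cG$.
\end{lemma}

{\bf Proof.}
By \cite{D15}, $M(Q)$ is the threshold for uniform spacetime bounds. So by the Palais--Smale property of \cite{TVZ08}, a subsequence of $V_n(t_n)$ converges in $L^2$ modulo $\cG$. By Lemma \ref{Lem-stab}, the limit generates a solution of mass $M(Q)$ that scatters in neither time direction.

By \cite{D23,D24}, an $L^2$ solution of mass $M(Q)$ that fails to scatter is a solitary wave or a pseudo-conformal transform of one. A pseudo-conformal transform that is not itself a solitary wave scatters in one direction. So the limit is a solitary wave.
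\hfill$\square$

\begin{lemma}[One-bubble quantization \cite{M93,MR05b}]\label{Lem-MR}
There is $\alpha_0>0$ with the following property. Let $V$ be an $H^1$ solution of \eqref{NLS} with $M(V)<M(Q)+\alpha_0$ that blows up at a finite time $T$. Then there are $g(t)\in\cG$, with scales tending to $0$, such that $V(t)-g(t)Q$ converges in $L^2$ as $t\to T$.
\end{lemma}

\begin{lemma}[Localized virial estimate {\cite[Proposition 2.3, Lemma 2.4]{Z26}}]\label{Lem-Zvir}
Let $v_1,\dots,v_K$ have mutual distances larger than $4r$. There are $m_*>0$ and a weight $\Phi\in C^4_b$, with $\Phi=|x-v_k|^2$ on $B(v_k,r)$ and $\Phi\ge r^2$ on $\Omega_r$, such that the following holds. Let $w$ be an $H^1$ solution of \eqref{NLS} on $[t',t'']$, with $t''-t'\le1$ and $\|w(t)\|_{L^2(\Omega_r)}^2\le m_*$ there. Then $\mathcal V=\int\Phi|w|^2dx$ satisfies
\[
\mathcal V'(t'')-\mathcal V'(t')\le16E(w)(t''-t')+C'-4\int_{t'}^{t''}\|\na w\|_{L^2(\Omega_{2r})}^2dt .
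\]
The constant $C'$ depends only on the points $v_k$, on $r$ and on a bound for $M(w)$.
\end{lemma}

\end{document}
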